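\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\P{\mathbb{P}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\MM{\mathcal{M}}
\def\OO{\mathcal{O}}
\def\bb{\mathfrak{b}}
\def\dd{\mathfrak{d}}
\def\Aut{\operatorname{Aut}}
\def\GL{\operatorname{GL}}
\def\Cr{\operatorname{Cr}}
\def\Cl{\operatorname{Cl}}
\def\conv{\operatorname{conv}}
\def\ord{\operatorname{ord}}
\def\Tr{\operatorname{Tr}}
\def\Div{\operatorname{div}}
\def\le{\leqslant}
\def\ge{\geqslant}

\title{Superrigid Fano varieties, large groups, and root systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension, we classify $G$-birationally superrigid Fano varieties for
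all finite groups $G$ of sufficiently large order. They are the powers of the
toric varieties spanned by the root systems of types $A$, $D$, and $E$.
Along the way we prove a conjecture of Cheltsov, Dubouloz, and Kishimoto.
We also show that for every non-trivial finite group $G$ there is a rational
$G$-Fano variety that is $G$-solid.
\end{abstract}

\sloppy
\maketitle

\section{Introduction}
\label{section:intro}

Conjugacy classes of finite subgroups $G$ of the Cremona group $\Cr_n(\C)$
correspond to rational $G$-Mori fibre spaces of dimension $n$, taken up to
birational maps that respect the group. Those whose base is a point are the
\emph{$G$-Fano varieties}, that is, terminal Fano varieties $X$ with a faithful
action of $G$ such that $\Cl(X)^G$ has rank~$1$. Such a variety is
\emph{$G$-birationally superrigid} if every $G$-equivariant birational map from
it to a $G$-Mori fibre space is an isomorphism. It is \emph{$G$-solid} if it has
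no such map to a $G$-Mori fibre space with a base of positive dimension.

Superrigid varieties are a basic tool for telling conjugacy classes apart, and
they are usually found one at a time. For instance, Cheltsov, Przyjalkowski, and
Shramov~\cite{CPS} obtained two new icosahedral subgroups of $\Cr_3(\C)$ from the
Burkhardt quartic and the Barth sextic double solid; see~\cite{CS} for more
examples. One would like to know all superrigid varieties. We find them in every
dimension, apart from those whose group has bounded order.

Let $\Phi$ be a simply laced root system, let $N$ be its root lattice, and put
$T=N\otimes\C^*$. Denote by $X_\Phi$ the toric Fano variety whose fan consists of
the cones over the faces of the convex hull $\conv(\Phi)$. The group
$T\rtimes\Aut(\Phi)$ acts on it. If $\Phi=R^k$ is the orthogonal sum of $k$ copies
of $R$, then $X_\Phi=(X_R)^k$. Our main result is the following.

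\begin{theorem}
\label{theorem:ADE}
For every $n\ge 2$ there is a constant $c(n)$ with the following property.
Let $X$ be a $G$-Fano variety of dimension $n$ with $|G|>c(n)$. Then $X$ is
$G$-birationally superrigid if and only if there is an isomorphism
$X\cong X_\Phi$, where
$$
\Phi=R^k,\qquad R\in\{A_r\ (r\ge 1),\ D_r\ (r\ge 4),\ E_6,\ E_7,\ E_8\},
$$
that identifies $G$ with a subgroup of $T\rtimes\Aut(\Phi)$ whose image $W$ in
$\Aut(\Phi)$ satisfies
\begin{equation}
\label{eq:star}
\Phi\subset\conv(Wv)\quad\text{for every non-zero } v\in N.
\end{equation}
Condition~\eqref{eq:star} holds whenever $W$ contains the Weyl group of $\Phi$ and
is transitive on the $k$ copies of $R$.
\end{theorem}

Thus each of these varieties does occur, and with arbitrarily large groups: take
$T[\ell]\rtimes\Aut(\Phi)$, where $T[\ell]$ is the $\ell$-torsion subgroup and
$\ell\gg 0$. For any given $W$, condition~\eqref{eq:star} is a finite check, see
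Remark~\ref{remark:finite}. Note that $X$ is not assumed to be rational in
Theorem~\ref{theorem:ADE}.

The variety $X_{A_r}$ is the hypersurface $x_0\cdots x_r=y_0\cdots y_r$ in
$(\P^1)^{r+1}$. For $n=2$ our list consists of $\P^1\times\P^1$ and the del Pezzo
surface of degree $6$, cf.~\cite{DI}. For $n=3$ it consists of $(\P^1)^3$ and
$X_{A_3}$. These two threefolds were singled out among the toric ones, and proved
to be superrigid for large groups, by Cheltsov, Dubouloz, and
Kishimoto~\cite{CDK}. For $n=4$ the root systems are $A_1^4$, $A_2^2$, $A_4$,
and $D_4$. In arbitrary dimension, Cheltsov, Mangolte, and Shramov~\cite{CMS}
showed that only finitely many finite groups make $\P^n$ birationally rigid when
$n\ge 3$.

The first step towards Theorem~\ref{theorem:ADE} is the corresponding statement
for solid varieties.

\begin{theorem}
\label{theorem:solid}
Let $X$ be a $G$-Fano variety of dimension $n\ge 2$ with $|G|>c(n)$. Then $X$ is
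$G$-solid if and only if $X$ is a toric variety whose torus $T$ is normalized
by $G$, and the representation of $G$ on the characters of $T$ is irreducible
over $\Q$. For the ``if'' part, the assumption on $|G|$ can be replaced by
\begin{equation}
\label{eq:bound}
|G\cap T|>\big(2(n+1)\sqrt{n}\big)^n.
\end{equation}
\end{theorem}

In~\cite{CDK} it is shown that a toric Fano variety is solid for a group
containing and normalizing the whole torus exactly when this representation is
irreducible. It is conjectured there that solidity persists for all large finite
subgroups with the same action on the characters, and this is proved for
threefolds. Theorem~\ref{theorem:solid} proves the conjecture in all dimensions.

Our method also applies when the group is fixed and the dimension varies.

\begin{theorem}
\label{theorem:all}
For every non-trivial finite group $G$ there is a rational $G$-Fano variety that
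is $G$-solid. Moreover, there is $\varepsilon>0$, depending on $G$, such that for
infinitely many $n$ these varieties give at least $n^{\varepsilon n}$ pairwise
non-conjugate subgroups of $\Cr_n(\C)$ isomorphic to $G$.
\end{theorem}

For comparison, a group of prime order with a solid action on a rational surface
has order $2$, $3$, or $5$, see~\cite{DI}. We do not know whether ``solid'' can be
replaced by ``birationally superrigid'' in Theorem~\ref{theorem:all}.

All three theorems rest on Lemma~\ref{lemma:key}, which bounds the singularities
of a Laurent polynomial in terms of its Newton polytope. Its proof combines
multiplier ideals with the multiplication maps of a toric variety; for the use of
these maps in vanishing theorems, see~\cite{Fujino}. The idea of reducing
rigidity to a comparison of toric models is taken from~\cite{CDK}. Combining
boundedness of Fano varieties with Jordan's theorem goes back to Prokhorov and
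Shramov~\cite{PS}; for earlier results relating large finite groups to toric
geometry, see~\cite[\S8]{Moraga}. The role of cyclotomic ideal classes in
rationality questions is classical, see~\cite{Lenstra}.

\medskip
\textbf{Notation and conventions.}
We work over $\C$, and $G$ is always finite. Throughout, $N$ is a lattice of rank
$n\ge 2$, its dual is $M$, and $T=\operatorname{Spec}\C[M]$. We write $x^u$ for the
character given by $u\in M$. The automorphism group of the variety $T$ is
$\Aut(T)=T\rtimes\GL(N)$. The \emph{linear part} of a subgroup of $\Aut(T)$ is its
image in $\GL(N)$. A subgroup of $\GL(N)$ is \emph{irreducible} if it acts
irreducibly on $N_\Q$.

\section{Laurent polynomials}
\label{section:Laurent}

Let $\Omega=\frac{dx_1}{x_1}\wedge\dots\wedge\frac{dx_n}{x_n}$ be the invariant
volume form on $T$. Let $E$ be a prime divisor on a normal variety birational to
$T$. Define $v_E\in N$ and $a(E)\in\Z$ by
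$$
\langle u,v_E\rangle=\ord_E(x^u),\qquad a(E)=1+\ord_E(\Omega).
$$
Then $a(E)$ is the log discrepancy of $E$ with respect to $(Y,B)$, where $Y$ is any
complete toric variety containing $T$ and $B=Y\setminus T$. In particular,
$a(E)\ge 0$. If $v_E=0$, then $E$ has a center on the smooth variety $T$, so that
either $E$ is a divisor on $T$, or $a(E)\ge 2$.

\begin{lemma}
\label{lemma:key}
Let $M'\subset M$ be a sublattice of finite index. Let $f$ be a non-zero Laurent
polynomial whose exponents lie in one coset of $M'$, and let $\Delta$ be its
Newton polytope. Let $c$ be a positive rational number such that
$c(\Delta-\Delta)\cap M'=\{0\}$. Then for every $E$ one has
$$
\ord_E(f)\le\min_{u\in\Delta}\langle u,v_E\rangle+\frac{a(E)}{c}.
$$
\end{lemma}

\begin{proof}
Put $\psi(v)=\min_{u\in\Delta}\langle u,v\rangle$. Choose a smooth projective toric
variety $Y\supset T$ such that $\psi$ is linear on each cone of its fan. Let
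$B=\sum B_i$ be its boundary, and put
$$
L=-\sum\psi(v_{B_i})B_i,\qquad D=\Div(f)+L.
$$
The divisor $L$ is nef, and its polytope is $\Delta$. In the chart given by a
maximal cone $\sigma$, the divisor $D$ is defined by $x^{-u_\sigma}f$, where
$u_\sigma$ is the vertex of $\Delta$ that represents $\psi$ on $\sigma$. This is a
regular function with a non-zero constant term. Thus $D$ is effective and contains
no $T$-fixed points. Using a chart that meets the center of $E$, we get
$\ord_E(D)=\ord_E(f)-\psi(v_E)$. So we have to show that $(Y,B+cD)$ is log
canonical.

Fix a very ample $T$-invariant divisor $H$ such that $C=(n+1)H-B$ is ample, and
let $\Delta_C$ be the polytope of $C$. Since $\Delta$ is compact and $M'$ is
discrete, for all large integers $\ell$ we have
\begin{equation}
\label{eq:no-points}
\Big(c(\Delta-\Delta)+\tfrac{1}{\ell}(\Delta_C-\Delta_C)\Big)\cap M'=\{0\}.
\end{equation}
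Take such an $\ell$ with $c\ell\in\Z$. Let $\pi\colon Y\to Y$ be the finite morphism
that extends $t\mapsto t^\ell$, and let $\mathcal{J}$ be the multiplier ideal of
$c\pi^*D\sim_\Q c\ell L$. By Nadel vanishing and Castelnuovo--Mumford regularity
\cite[Proposition~9.4.26]{Lazarsfeld}, the sheaf
$$
\OO_Y\big(K_Y+c\ell L+(n+1)H\big)\otimes\mathcal{J}
\cong\OO_Y(c\ell L+C)\otimes\mathcal{J}
$$
is globally generated. Its sections are Laurent polynomials with exponents in
$c\ell\Delta+\Delta_C$.

Consider the finite subgroup of $T$ on which all characters from $\ell M'$ are
trivial. It preserves $\pi^*D$, and hence $\mathcal{J}$. Therefore our space of
sections is spanned by polynomials whose exponents lie in one coset of $\ell M'$.
By~\eqref{eq:no-points}, every such polynomial is a monomial. Hence the zero locus
of $\mathcal{J}$ is $T$-invariant. It lies in the support of $\pi^*D$, which
contains no $T$-fixed points, so it is empty.

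Thus $(Y,c\pi^*D)$ is Kawamata log terminal. Since
$$
K_Y+c\pi^*D=\pi^*\Big(K_Y+\big(1-\tfrac{1}{\ell}\big)B+cD\Big),
$$
the same holds for $(Y,(1-\frac{1}{\ell})B+cD)$ by \cite[Proposition~5.20]{KM}.
It remains to let $\ell\to\infty$.
\end{proof}

\section{Toric Mori fibre spaces}
\label{section:Mori}

In this section we find all equivariant Mori fibre spaces birational to certain
tori and their quotients. We need the following form of the Noether--Fano
inequality, see \cite{Corti} and \cite[Chapter~3]{CS}. We recall the argument,
since we use it in arbitrary dimension.

\begin{lemma}
\label{lemma:NF}
Let $X$ be a $G$-Fano variety, let $\tau\colon V\to S$ be a $G$-Mori fibre space,
and let $\phi\colon X\dashrightarrow V$ be a $G$-equivariant birational map. Choose
a very ample divisor $H=-rK_V+\tau^*L$, where $r>0$ and $L$ is ample and
$G$-invariant. Let $\MM\sim_\Q-mK_X$ be the proper transform of $|H|$. If
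$(X,\frac{1}{m}\MM)$ is canonical, then $S$ is a point and $\phi$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $\alpha\colon Y\to X$ and $\beta\colon Y\to V$ be a common equivariant
resolution. By assumption, $K_Y+\frac{1}{m}\beta^*H\sim_\Q F$ for an effective
$\alpha$-exceptional divisor $F$. On the other hand,
$$
F\sim_\Q\beta^*\Big(\big(\tfrac{1}{m}-\tfrac{1}{r}\big)H+\tfrac{1}{r}\tau^*L\Big)+F',
$$
where $F'=K_Y-\beta^*K_V$ contains every $\beta$-exceptional divisor with a positive
coefficient. Pushing forward to $V$ and restricting to a general fibre of $\tau$,
we get $r\ge m$. Since $F$ has Iitaka dimension $0$, it follows that $r=m$, that $S$
is a point, and that $F=F'$. So every $\beta$-exceptional divisor is
$\alpha$-exceptional. For both morphisms, the number of $G$-orbits of exceptional
divisors is $\operatorname{rk}\Cl(Y)^G-1$. Hence $\phi$ is an isomorphism in
codimension one. As $-K_X$ and $-K_V$ are ample, it is an isomorphism.
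\end{proof}

Let $W\subset\GL(N)$ be a finite irreducible group, and fix a $W$-invariant
Euclidean norm on $N_\R$. The orbit of a non-zero $v\in N$ spans $N_\R$ and has sum
zero. Thus $0$ is an interior point of $\conv(Wv)$, and
$$
P_v=\big\{u\in M_\R\ \big|\ \langle u,wv\rangle\ge-1\text{ for all }w\in W\big\}
$$
is a bounded polytope. We say that $Q=\conv(Wv)$ is a \emph{minimal polytope} if
its only lattice points are $0$ and its vertices. Every polytope $\conv(Wv)$
contains a minimal one: take the convex hull of the orbit of its shortest non-zero
lattice point.

The cones over the faces of a minimal polytope $Q$ define a terminal toric Fano
variety $X_Q$. Every finite group $\widehat{G}\subset\Aut(T)$ with linear part $W$
acts on $X_Q$, and is transitive on the boundary divisors. These generate
$\Cl(X_Q)$, so that $X_Q$ is a $\widehat{G}$-Fano variety.

\begin{proposition}
\label{proposition:main}
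Let $\widehat{G}\subset\Aut(T)$ be a finite group with irreducible linear part $W$,
and let $M'\subset M$ be the lattice of characters trivial on $\widehat{G}\cap T$.
Let $\Gamma$ be a normal subgroup of $\widehat{G}$, and put $G=\widehat{G}/\Gamma$.
Suppose that
\begin{itemize}
\item[(a)] $2(P_v-P_v)\cap M'=\{0\}$ for every non-zero $v\in N$;
\item[(b)] $a(E)\ge 2e$ whenever the inertia group of $\ord_E$ in $\Gamma$ has order
$e>1$.
\end{itemize}
Then $X_Q/\Gamma$ is a $G$-Fano variety for every minimal polytope $Q$. If
$V\to S$ is a $G$-Mori fibre space and $\phi\colon T/\Gamma\dashrightarrow V$ is a
$G$-equivariant birational map, then $S$ is a point, and $\phi$ extends to an
isomorphism $X_Q/\Gamma\to V$ for some minimal polytope~$Q$.
\end{proposition}

Condition (b) is vacuous if $\Gamma$ is trivial, which will be the case until
Section~\ref{section:cyclotomic}.

\begin{proof}
Every prime divisor $E$ on $X_Q$ has $a(E)\le 1$. So the morphism
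$X_Q\to X_Q/\Gamma$ is \'etale in codimension one by (b). When we pass to the
quotient, the log discrepancy of any $E$ is divided by the order $e$ of its inertia
group, see the proof of \cite[Proposition~5.20]{KM}. The log discrepancy of $E$ with
respect to $X_Q$ is at least $a(E)$. Since $X_Q$ is terminal, (b) shows that
$X_Q/\Gamma$ is terminal. Hence it is a $G$-Fano variety.

Choose $H$ on $V$ as in Lemma~\ref{lemma:NF}. The mobile linear system induced by
$|H|$ on $T$ is given by a space $U$ of Laurent polynomials without a common factor.
This space is unique up to multiplication by a monomial, so each element of
$\widehat{G}$ maps $U$ to a monomial multiple of $U$. Translations do not change
exponents, so $\widehat{G}\cap T$ preserves $U$. Thus $U$ is spanned by polynomials
whose exponents lie in one coset of $M'$.

Let $\Delta$ be the convex hull of all exponents that occur in $U$, and let
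$u_0\in M_\Q$ be the average of its vertices. The rational polytope $\Delta-u_0$ is
$W$-invariant and is not a point. So it contains $0$ in its interior. The function
$$
h(v)=-\min_{u\in\Delta}\langle u-u_0,v\rangle
$$
is therefore convex, $W$-invariant, and positive away from $0$. Let $m$ be its
minimum on $N\setminus\{0\}$, and let $v_0$ be a shortest lattice vector with
$h(v_0)=m$. Put $Q=\conv(Wv_0)$. A non-zero lattice point of $Q$ other than a vertex
would be shorter than $v_0$ and would satisfy $h\le m$. Hence $Q$ is minimal. We
also have
\begin{equation}
\label{eq:inclusion}
\Delta-u_0\subset mP_{v_0}.
\end{equation}

Let $B$ be the boundary of $X_Q$. The mobile linear system $\MM$ defined by $U$ on
$X_Q$ consists of the divisors
$$
\Div(f)-\Div(x^{u_0})+mB,\qquad 0\ne f\in U,
$$
where $\Div(x^{u_0})$ is understood as a $\Q$-divisor. Thus $\MM\sim_\Q-mK_{X_Q}$,
and the log discrepancy of $E$ with respect to $(X_Q,\frac{1}{m}\MM)$ equals
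$$
b(E)=a(E)-\frac{1}{m}\Big(\min_{f\in U}\ord_E(f)-\langle u_0,v_E\rangle\Big).
$$
Choose $f\in U$ whose exponents lie in one coset of $M'$ and include a point where
$\langle\,\cdot\,,v_E\rangle$ attains its minimum on $\Delta$.
By~\eqref{eq:inclusion} and (a), Lemma~\ref{lemma:key} applies to $f$ with $c=2/m$.
It gives
$$
b(E)\ge\frac{a(E)}{2}+\frac{h(v_E)}{m}.
$$

Suppose that $E$ is exceptional over $X_Q$. If $e>1$, then $b(E)\ge e$ by (b). If
$e=1$, then $b(E)\ge 1$, because either $v_E\ne 0$ and $h(v_E)\ge m$, or $v_E=0$ and
$a(E)\ge 2$. So $b(E)/e\ge 1$ in all cases. The system $\MM$ is the pull-back of the
proper transform $\overline{\MM}$ of $|H|$ on $X_Q/\Gamma$, and we have shown that
$(X_Q/\Gamma,\frac{1}{m}\overline{\MM})$ is canonical. Now apply
Lemma~\ref{lemma:NF}.
\end{proof}

\section{Large groups and root systems}
\label{section:roots}

In this section we prove Theorems~\ref{theorem:solid} and~\ref{theorem:ADE}.

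\begin{lemma}
\label{lemma:large}
Let $G\subset\Aut(T)$ be a finite group with irreducible linear part that
satisfies~\eqref{eq:bound}. Then Proposition~\ref{proposition:main} applies with
$\widehat{G}=G$ and trivial $\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $0\ne u\in 2(P_v-P_v)\cap M'$. The centroid of $P_v$ is $W$-invariant,
so it is the origin. By Minkowski's classical inequality for the centroid of a
convex body, we have $-P_v\subset nP_v$. Thus $\langle\,\cdot\,,wv\rangle$ takes
values in $[-1,n]$ on $P_v$, and
$$
|\langle u,wv\rangle|\le 2(n+1)\quad\text{for all }w\in W.
$$
Choose linearly independent $u_1,\ldots,u_n\in Wu$ and $v_1,\ldots,v_n\in Wv$. The
lattice $M'$ is $W$-invariant, so it contains all $u_i$. Therefore
$\det(\langle u_i,v_j\rangle)$ is a non-zero multiple of $[M:M']=|G\cap T|$.
Hadamard's inequality now contradicts~\eqref{eq:bound}.
\end{proof}

\begin{lemma}
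\label{lemma:torus}
There is a constant $c_0(n)$ such that for every $G$-Fano variety $X$ of dimension
$n$, the group $G$ normalizes a (possibly trivial) torus $T_X\subset\Aut(X)$ with
$[G:G\cap T_X]\le c_0(n)$.
\end{lemma}

\begin{proof}
Terminal Fano varieties of dimension $n$ form a bounded family~\cite{Birkar}. Hence
there are $m$ and $d$, depending only on $n$, such that $-mK_X$ is very ample, the
dimension of $U=H^0(X,-mK_X)$ is bounded in terms of $n$, and $X$ is cut out in
$\P(U^\vee)$ by the space $I\subset\operatorname{Sym}^dU$ of all forms of degree $d$
vanishing on it.

The group $G$ acts faithfully on $U$. By Jordan's theorem, it has a normal abelian
subgroup $F$ of bounded index. Let $S\cong(\C^*)^s$ be the subgroup of $\GL(U)$ that
acts by a scalar on each eigenspace of $F$, and let $S'\subset S$ be the stabilizer
of $I$. Then $S'$ contains $F$, acts on $X$, and is normalized by $G$.

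The group $S'$ is the stabilizer in $S$ of a line in
$\bigwedge^{\dim I}\operatorname{Sym}^dU$. So it is the intersection of the kernels
of some differences of weights of this representation. For fixed $n$ this leaves
finitely many possibilities for $s$ and for $S'\subset(\C^*)^s$. In particular, the
number of connected components of $S'$ is bounded. We take for $T_X$ the image in
$\Aut(X)$ of the identity component of $S'$.
\end{proof}

Increasing $c_0(n)$, we may assume that it also bounds the orders of finite
subgroups of $\GL_n(\Z)$. Put
$$
c(n)=c_0(n)\big(2(n+1)\sqrt{n}\big)^n.
$$
Then every finite subgroup of $\Aut(T)$ of order greater than $c(n)$
satisfies~\eqref{eq:bound}.

\begin{proof}[Proof of Theorem~\ref{theorem:solid}]
The ``if'' part follows from Lemma~\ref{lemma:large} and
Proposition~\ref{proposition:main}.

Suppose that $X$ is $G$-solid. We claim that $G$ normalizes no torus in $\Aut(X)$
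of dimension strictly between $0$ and $n$. Indeed, the rational quotient by such a
torus is a $G$-equivariant map $X\dashrightarrow Z$ with rational general fibre and
$0<\dim Z<n$. Choose $Z$ projective with a regular action of $G$, resolve the map
equivariantly, and run the $G$-Minimal Model Program over $Z$,
see~\cite{BCHM,Prokhorov}. The result is a $G$-Mori fibre space whose base
dominates $Z$, which is a contradiction.

The torus $T=T_X$ of Lemma~\ref{lemma:torus} is non-trivial, because $|G|>c_0(n)$.
It acts faithfully on $X$, so by the claim it has dimension $n$, and $X$ is toric.
A proper non-zero $G$-invariant subspace of $N_\Q$ would give a subtorus that
contradicts the claim. Hence the linear part of $G$ is irreducible.
\end{proof}

The next two lemmas explain where the root systems come from.

\begin{lemma}
\label{lemma:roots}
Let $W\subset\GL(N)$ be a finite group, and let $\Phi\subset N\setminus\{0\}$ be a
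$W$-orbit that satisfies~\eqref{eq:star}. Take any $W$-invariant Euclidean inner
product on $N_\R$, scaled so that $|\alpha|^2=2$ for $\alpha\in\Phi$. Then $\Phi$ is
a simply laced root system with root lattice $N$, and its irreducible components
are isomorphic.
\end{lemma}

\begin{proof}
Take a non-zero $v\in N$ and any $\alpha\in\Phi$. Since $\alpha\in\conv(Wv)$, there
is $w\in W$ with $(wv,\alpha)\ge(\alpha,\alpha)=2$. So the vector
$\beta=w^{-1}\alpha\in\Phi$ satisfies
\begin{equation}
\label{eq:descent}
|v-\beta|^2\le|v|^2-2.
\end{equation}
By descent, $\Phi$ generates $N$. The same inequality shows that $|v|^2\ge 2$ for
all non-zero $v\in N$. If $|v|^2<4$, it gives $|v-\beta|^2<2$, so that $v=\beta$.
Thus
$$
\Phi=\big\{v\in N\ \big|\ 0<|v|^2<4\big\}.
$$
In particular, $\Phi=-\Phi$. If $\alpha,\beta\in\Phi$ are distinct and
$(\alpha,\beta)>0$, then $|\alpha-\beta|^2<4$. Hence $\alpha-\beta\in\Phi$, and
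$(\alpha,\beta)=1$. It follows that the inner product is integral on $N$. Therefore
the reflections $s_\alpha(v)=v-(v,\alpha)\alpha$ preserve $N$, and so they preserve
$\Phi$. This shows that $\Phi$ is a simply laced root system. The group $W$ permutes
its components transitively.
\end{proof}

\begin{lemma}
\label{lemma:Weyl}
Let $\Phi$ be a simply laced root system with root lattice $N$. Suppose that
$W\subset\Aut(\Phi)$ contains the Weyl group and is transitive on the components of
$\Phi$. Then \eqref{eq:star} holds.
\end{lemma}

\begin{proof}
The group $W$ is transitive on $\Phi$, so it suffices to find one root in
$\conv(Wv)$. Write $v=\alpha_1+\dots+\alpha_s$ as a sum of the smallest possible
number of roots. Then $(\alpha_i,\alpha_j)\ge 0$, since otherwise
$\alpha_i+\alpha_j$ is a root or zero. Thus $(v,\alpha_1)\ge 2$. So $v-\alpha_1$ is
shorter than $v$ and lies on the segment that joins $v$ and $s_{\alpha_1}(v)$.
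Either $v=\alpha_1$, or we conclude by induction on $|v|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:ADE}]
Suppose that $X$ is $G$-birationally superrigid. Then it is $G$-solid. By
Theorem~\ref{theorem:solid}, it is toric, and $G$ is a subgroup of $\Aut(T)$ with
irreducible linear part $W$. For every minimal polytope $Q$, the identity map of $T$
is a $G$-equivariant birational map from $X$ to the $G$-Fano variety $X_Q$. It must
be an isomorphism, so the vertices of $Q$ are the primitive generators of the rays
of the fan of $X$. Hence there is only one minimal polytope. Let $\Phi$ be its set
of vertices. Every polytope $\conv(Wv)$ with $v\ne 0$ contains a minimal one, so
\eqref{eq:star} holds. By Lemma~\ref{lemma:roots}, the variety $X=X_\Phi$ has the
required form.

Conversely, suppose that $X=X_\Phi$ and that \eqref{eq:star} holds. Then the orbit
of every non-zero lattice vector spans $N_\Q$, so $W$ is irreducible. A minimal
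polytope $Q$ contains $\Phi$, so all roots are vertices of $Q$. The vertices form
one orbit, so $Q=\conv(\Phi)$. By Lemma~\ref{lemma:large} and
Proposition~\ref{proposition:main}, every $G$-equivariant birational map from $X$
to a $G$-Mori fibre space is an isomorphism.

The last assertion of the theorem is Lemma~\ref{lemma:Weyl}.
\end{proof}

\begin{remark}
\label{remark:finite}
Condition~\eqref{eq:star} holds if and only if $W$ is irreducible on $N_\R$ and
\eqref{eq:star} holds for the finitely many $v$ with $|v|^2<2n^2$.

Indeed, \eqref{eq:star} applied to a root shows that $\Phi$ is one orbit. The inner
product in Lemma~\ref{lemma:roots} is determined by which sums and differences of
elements of $\Phi$ lie in $\Phi\cup\{0\}$. So the invariant inner product is unique
up to scaling, and $W$ is irreducible on $N_\R$.

Conversely, assume irreducibility on $N_\R$, and take a unit vector $y$. The
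numbers $t_w=(wv,y)$ have mean $0$ and mean square $|v|^2/n$. Let $t$ be the largest
of them. Averaging the inequality $(t-t_w)(t_w+|v|)\ge 0$ gives $t\ge|v|/n$. So
$\conv(Wv)$ contains the ball of radius $|v|/n$, and this ball contains $\Phi$ once
$|v|^2\ge 2n^2$.
\end{remark}

\section{Cyclotomic tori}
\label{section:cyclotomic}

In this section we prove Theorem~\ref{theorem:all}. Now $\widehat{G}$ will contain
no translations, and condition (a) of Proposition~\ref{proposition:main} will come
from the choice of the lattice.

Fix a subgroup $H\subset G$ of prime order $p$, and put $k=[G:H]$. Let $q\ge p^3$ be
a power of $p$, and put $r=q/p$. Denote by $\mu_q$ the group of $q$-th roots of
unity. Put $K=\Q(\mu_q)$ and $K_0=\Q(\mu_r)$, and let $\OO$ and $\OO_0$ be their
rings of integers. Put $d=[K:\Q]\ge 4$, and let $\dd$ be the different of $K$. The
trace form identifies the dual lattice of a fractional ideal $\bb$ of $K$ with
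$\bb^{-1}\dd^{-1}$.

\begin{lemma}
\label{lemma:ideals}
If $q$ is large enough, then at least $q^{d/9}$ ideal classes $[\bb]$ of $K$ have
the following properties:
\begin{itemize}
\item[(i)] $\bb$ is a free $\OO_0$-module;
\item[(ii)] $\sum_{\zeta\in\mu_q}|\Tr(\alpha\beta\zeta)|>8q$ for all non-zero
$\alpha\in\bb^{-1}\dd^{-1}$ and $\beta\in\bb$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\OO$ is free over $\OO_0$, the Steinitz class of $\bb$ is the class of its
norm to $K_0$. Thus at least $h(K)/h(K_0)$ classes satisfy (i), where $h$ is the
class number. Write $h=h^+h^-$, where $h^+$ is the class number of the maximal real
subfield. The extension of the real subfields is totally ramified over $p$, so
$h^+(K_0)$ divides $h^+(K)$ by \cite[Proposition~4.11]{Washington}. By
\cite[Theorem~4.20]{Washington}, one has
$$
\log h^-\big(\Q(\mu_m)\big)\sim\tfrac{1}{4}\varphi(m)\log m\quad\text{as }m\to\infty.
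$$
Since $\varphi(r)\le d/2$, at least $q^{(1/8-o(1))d}$ classes satisfy (i). As
$q\le 2d$, it suffices to show that (ii) fails for at most $2^{12q}$ classes.

Suppose that (ii) fails for $\alpha$ and $\beta$. Put $\gamma=\alpha\beta$ and
$t_\zeta=\Tr(\gamma\zeta)\in\Z$. Then $\sum|t_\zeta|\le 8q$, and orthogonality of
characters of $\mu_q$ gives
$$
q\gamma=\sum_{\zeta\in\mu_q}t_\zeta\zeta^{-1}.
$$
Hence there are at most $2^q\binom{9q}{q}\le 2^{10q}$ possibilities for $\gamma$,
and all conjugates of $\gamma$ have absolute value at most $8$. The norm of $\dd$ is
at most $q^d$. So the integral ideal
$$
\gamma\dd=(\alpha\bb\dd)(\beta\bb^{-1})
$$
has norm at most $(8q)^d\le q^{2d}$. The prime of $K$ over $p$ is principal. The
norm of any other prime is congruent to $1$ modulo $q$, so $\gamma\dd$ has at most
$2d$ such prime factors, counted with multiplicity. Therefore its integral divisors
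lie in at most $2^{2d}\le 2^{2q}$ classes. One of them is $[\bb]^{-1}$, which gives
the required bound.
\end{proof}

Fix $\bb$ as in Lemma~\ref{lemma:ideals}, and put $N=\bb^{\oplus k}$ and $n=kd$. The
wreath product $\mu_q\wr\mathfrak{S}_k$ acts faithfully on $N$. The left action of
$G$ on itself commutes with the free right action of $H$, which gives an embedding
$G\subset H\wr\mathfrak{S}_k$. Choose a surjection $\mu_q\to H$, and let
$$
\widehat{G}\subset\mu_q\wr\mathfrak{S}_k\subset\GL(N)\subset\Aut(T)
$$
be the preimage of $G$. Then $G=\widehat{G}/\Gamma$, where $\Gamma=\mu_r^k$. The
group $\widehat{G}$ permutes the $k$ summands of $N$ transitively, and the
stabilizer of a summand acts on it through the whole of $\mu_q$. In the notation of
Proposition~\ref{proposition:main}, we have $W=\widehat{G}$ and $M'=M$. Write
$T=T_1\times\dots\times T_k$ for the decomposition given by the summands.

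\begin{lemma}
\label{lemma:rational}
The variety $T/\Gamma$ is rational.
\end{lemma}

\begin{proof}
It is enough to consider $T_1/\mu_r$. The module $\OO_0$ is the quotient of
$\Z[\mu_r]$ by the span of the sums over the cosets of $\mu_p$. So the torus with
cocharacter lattice $\OO_0$ is open in a product of $r/p$ copies of $\P^{p-1}$, and
$\mu_r$ acts by permuting the $r$ homogeneous coordinates. Normalizing the sum of the
coordinates in each factor to be $1$, we see that this action is birational to an
action by affine transformations of an affine space, and hence to a linear one.
Since $\bb\cong\OO_0^p$, the same is true for $T_1$. A linear action of $\mu_r$ is
diagonalizable, so its quotient is toric.
\end{proof}

\begin{lemma}
\label{lemma:conditions}
The groups $\widehat{G}$ and $\Gamma$ satisfy the assumptions of
Proposition~\ref{proposition:main}.
\end{lemma}

\begin{proof}
Take a non-zero $v\in N$. Averaging over all factors of $\Gamma$ but one, we see that
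$\conv(Wv)$ contains the projection of $v$ to each summand. Hence for every $j$ it
contains the $\mu_q$-orbit of a non-zero element $\beta_j$ of the $j$-th summand.
These orbits span $N_\Q$, so $W$ is irreducible.

If $u=(u_1,\ldots,u_k)\in P_v$, then the $q$ numbers
$\langle u_j,\zeta\beta_j\rangle$ are at least $-1$ and have sum zero. So the sum of
their absolute values is at most $2q$. For $u\in 2(P_v-P_v)$ this sum is at most
$8q$. If moreover $u\in M$, then all $u_j$ vanish by Lemma~\ref{lemma:ideals}(ii).
This proves (a).

Suppose that the inertia group of $\ord_E$ in $\Gamma$ has order $e>1$. It is cyclic;
let $g$ be a generator. Since $e$ is a prime power, $g$ acts on some summand, say the
first, as multiplication by a primitive $e$-th root of unity. The vector $v_E$ is
fixed by $g$, so its first component is zero, and $E$ has a center on $T_1$. This
center is fixed pointwise by $g$. Since $g$ has finitely many fixed points on $T_1$,
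the center is a point.

Choose local coordinates $z_1,\ldots,z_d$ at this point that are eigenfunctions of
$g$. Their eigenvalues are the $d$ conjugates of a primitive $e$-th root of unity
in $K$, so they split into $d/2$ mutually inverse pairs. Modulo higher order terms,
$g$ multiplies a local equation of $E$ by a primitive $e$-th root of unity $\xi$.
Then the eigenvalue of $z_i$ is $\xi^{\ord_E(z_i)}$. So the orders of the two
coordinates in each pair add up to a positive multiple of $e$. Up to a function
invertible along $E$, we have
$$
\Omega=z_1\cdots z_d\,\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}\wedge\Omega',
$$
where $\Omega'$ is the invariant volume form on $T_2\times\dots\times T_k$. A wedge
product of logarithmic differentials has at most a simple pole along $E$. Hence
$a(E)\ge\sum\ord_E(z_i)\ge ed/2\ge 2e$, which proves~(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:all}]
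By Lemmas~\ref{lemma:rational} and~\ref{lemma:conditions} and
Proposition~\ref{proposition:main}, for every minimal polytope $Q$ the variety
$X_Q/\Gamma$ is a rational $G$-Fano variety that is $G$-solid.

Suppose that ideals $\bb$ and $\bb'$ as in Lemma~\ref{lemma:ideals} give conjugate
subgroups of $\Cr_n(\C)$. We mark the objects built from $\bb'$ with a prime. Twist
one of the actions by a suitable automorphism of $G$ and apply
Proposition~\ref{proposition:main}. We obtain an isomorphism
$X_Q/\Gamma\cong X_{Q'}/\Gamma'$ that conjugates one copy of $G$ to the other.

The form $\Omega$ is $\Gamma$-invariant, since roots of unity in $K$ have norm $1$.
So the image of the toric boundary is an anticanonical divisor on $X_Q/\Gamma$. It is
the only effective one. Indeed, if $v$ is a vertex of $Q$, then the sections of
$-K_{X_Q}$ are spanned by the lattice points of $P_v\subset 2(P_v-P_v)$, and by (a)
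the only such point is $0$. Hence our isomorphism restricts to
$T/\Gamma\cong T'/\Gamma'$.

The group $\Gamma$ acts freely on $T$ in codimension one. So the smooth locus of
$T/\Gamma$ has fundamental group $N\rtimes\Gamma$, and the lifts of the elements of
$G$ to its universal cover form the group $N\rtimes\widehat{G}$. In this group, $N$
is the set of elements with finite conjugacy class. We thus get an isomorphism
$N\cong N'$ that conjugates $\widehat{G}$ to $\widehat{G}'$ and $\Gamma$ to
$\Gamma'$. It maps summands to summands, because they span the isotypic components
for $\Gamma$ and $\Gamma'$. So there is an additive isomorphism $\bb\cong\bb'$ that
normalizes $\mu_q$. It is semilinear with respect to an automorphism of $K$, so the
classes $[\bb]$ and $[\bb']$ are Galois conjugate.

Therefore we obtain at least $q^{d/9}/d$ conjugacy classes. For large $q$ this
exceeds $n^{\varepsilon n}$ with $\varepsilon=\frac{1}{10k}$.
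\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Bi21]{Birkar}
C.~Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties},
Ann. of Math. \textbf{193} (2021), 347--405.

\bibitem[BCHM10]{BCHM}
C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, \emph{Existence of minimal models for
varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[CDK20]{CDK}
I.~Cheltsov, A.~Dubouloz, T.~Kishimoto, \emph{Toric $G$-solid Fano threefolds},
arXiv:2007.14197.

\bibitem[CMS26]{CMS}
I.~Cheltsov, F.~Mangolte, C.~Shramov, \emph{On $G$-birational rigidity of projective
spaces}, arXiv:2604.20427.

\bibitem[CPS16]{CPS}
I.~Cheltsov, V.~Przyjalkowski, C.~Shramov, \emph{Burkhardt quartic, Barth sextic, and
the icosahedron}, arXiv preprint, 2016.

\bibitem[CS15]{CS}
I.~Cheltsov, C.~Shramov, \emph{Cremona groups and the icosahedron}, CRC Press, 2015.

\bibitem[Co95]{Corti}
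A.~Corti, \emph{Factoring birational maps of threefolds after Sarkisov},
J. Alg. Geom. \textbf{4} (1995), 223--254.

\bibitem[DI09]{DI}
I.~Dolgachev, V.~Iskovskikh, \emph{Finite subgroups of the plane Cremona group},
Progress in Mathematics \textbf{269} (2009), 443--548.

\bibitem[Fu07]{Fujino}
O.~Fujino, \emph{Multiplication maps and vanishing theorems for toric varieties},
Math. Z. \textbf{257} (2007), 631--641.

\bibitem[KM98]{KM}
J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties},
Cambridge University Press, 1998.

\bibitem[La04]{Lazarsfeld}
R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Le74]{Lenstra}
H.~Lenstra, \emph{Rational functions invariant under a finite abelian group},
Invent. Math. \textbf{25} (1974), 299--325.

\bibitem[Mo26]{Moraga}
J.~Moraga, \emph{Cluster type varieties}, arXiv:2602.23584.

\bibitem[Pr21]{Prokhorov}
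Yu.~Prokhorov, \emph{Equivariant minimal model program},
Russian Math. Surveys \textbf{76} (2021), 461--542.

\bibitem[PS16]{PS}
Yu.~Prokhorov, C.~Shramov, \emph{Jordan property for Cremona groups},
Amer. J. Math. \textbf{138} (2016), 403--418.

\bibitem[Wa97]{Washington}
L.~Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.

\end{thebibliography}
\end{document}
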